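\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\numberwithin{thm}{subsection}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ord}{ord}
\def\bC{\mathbb{C}}
\def\bQ{\mathbb{Q}}
\def\bZ{\mathbb{Z}}
\def\bG{\mathbf{G}}
\def\fg{\mathfrak{g}}
\def\fh{\mathfrak{h}}
\def\fsl{\mathfrak{sl}}
\def\cB{\mathcal{B}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cP{\mathcal{P}}
\def\cU{\mathcal{U}}
\def\wh{\widehat}

\begin{document}

\title[Kummer factors]{On regularizability and Kummer factors for birational actions of higher-rank lattices}
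\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\ge 10$, and let $\Gamma$ be a finite-index subgroup of $\SL(n,\bZ)$ or any irreducible lattice of $\bQ$-rank $n$. We prove a dichotomy for birational actions of $\Gamma$ on complex projective varieties of dimension at most $n^2/8$. Either the action is virtually conjugate into the connected automorphism group of a projective model, or a generically finite cover maps equivariantly onto a family of tori or abelian varieties with a linear action. For $\SL(n,\bZ)$, birational actions were previously understood up to dimension $n-1$. We deduce a classification of the non-regularizable actions up to dimension $2n-2$ when $n\ge 15$, and we show that the second alternative does not occur for $\SL(n,\bZ[1/N])$, $N\geq 2$. The main tool is an algebraicity criterion for formal functions at a fixed point.
\end{abstract}

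\maketitle

\section{Introduction}

\subsection{Zimmer's program for birational actions}
Zimmer's program \cite{Zimmer} makes two predictions about higher-rank lattices: they have no infinite action in small dimension, and the actions that exist in larger dimension are built from algebraic constructions. This paper is about the second prediction, for actions by birational transformations of complex varieties.

For surfaces the problem is solved. After work of D\'eserti \cite{Deserti}, Cantat \cite{CantatTits} and Cantat--Cornulier \cite{CC}, Zhao \cite{Zhao} proved that every birational action of an irreducible higher-rank lattice on a surface virtually comes from the action of a connected algebraic group.

In higher dimension, Cantat--Xie \cite{CX} proved that a finite-index subgroup of $\SL(n,\bZ)$, $n\ge3$, has no infinite birational action in dimension less than $n-1$, and they determined the actions in dimension $n-1$. Cornulier \cite{Cornulier} and Lonjou--Urech \cite{LU} showed that a birational action of a group with property FW is regular on some model. That model need not be complete, so this gives no control on degrees. To our knowledge, birational actions of $\SL(n,\bZ)$ have not been described in any dimension $\ge n$. Dimension $n$ has been reached in two settings where compactness is available: by Cantat--Zeghib \cite{CZ} for automorphisms of compact K\"ahler manifolds, and by Rodriguez Hertz--Wang \cite{RHW} for real-analytic actions on compact real manifolds.

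Here we treat a range of dimensions which is quadratic in $n$. We make no assumption on the variety, on invariant measures, or on periodic points.

\subsection{Regularizability and Kummer factors}
Let $X$ be an irreducible complex projective variety and let $\rho:\Gamma\to\Bir(X)$ be a homomorphism. Following \cite{Zhao}, we call $\rho(\Gamma)$ \emph{virtually isotopically projectively regularizable} if it is birationally conjugate to a group of automorphisms of a smooth projective variety $X_0$, with a finite-index subgroup in $\Aut^0(X_0)$. No other notion of regularizability is used below, so we simply say that $\rho$ is \emph{regularizable}. By Weil's theorem, this holds if and only if the degrees of the maps $\rho(\gamma)$ are bounded; see \cite{Weil} and \cite[\S2]{CantatMorph}.

Zhao's theorem does not extend as it stands to higher dimension. The group $\SL(n,\bZ)$ acts with unbounded degrees on $(\bC^*)^n$, and on $E^n$ for an elliptic curve $E$. One can divide these examples by finite groups, let $E$ vary in a family, and take products with regularizable actions. There are also twisted extensions, such as the total space of the Poincar\'e bundle over $E^n\times (E^n)^\vee$.

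We say that $\rho$ has a \emph{Kummer factor} if there are a finite-index subgroup $\Gamma'<\Gamma$, a birational action of $\Gamma'$ on a variety $X'$, and dominant $\Gamma'$-equivariant rational maps
\[
X\dashleftarrow X'\dashrightarrow A
\]
with the following properties. The map $X'\dashrightarrow X$ is generically finite. The variety $A$ is the total space of a family of algebraic tori, or of abelian varieties, of positive dimension. The group $\Gamma'$ acts on each fiber by group automorphisms, and no finite-index subgroup fixes a non-zero vector in the Lie algebra of the generic fiber.

\subsection{Main results}\label{ss:main}
Let $\bG$ be a simply connected, $\bQ$-almost simple algebraic group over $\bQ$, of $\bQ$-rank $r$. Put $n=r+1$ if its relative root system has type $A_r$, and $n=r$ otherwise. \emph{We assume that $n\ge 10$.} By Margulis' arithmeticity theorem, every irreducible lattice of $\bQ$-rank at least $10$ is virtually isomorphic to an arithmetic subgroup of such a group.

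\begin{mainthm}\label{thm:dichotomy}
Let $\Gamma<\bG(\bQ)$ be an arithmetic subgroup, and let $X$ be a complex projective variety of dimension at most $n^2/8$. A homomorphism $\rho:\Gamma\to\Bir(X)$ is either regularizable or has a Kummer factor, and not both.
\end{mainthm}

For example, let $K$ be a number field. A non-trivial $\bQ$-representation of $\operatorname{Res}_{K/\bQ}\SL_n$ has dimension at least $n[K:\bQ]$. Applying this to the first homology of a fiber of $A$, we see that every action of $\SL(n,\mathcal O_K)$ in dimension $d\le n^2/8$ is regularizable as soon as $d<n[K:\bQ]/2$.

Near the critical dimension, the Kummer factor accounts for the whole action. The next statement is a birational counterpart of the theorem of Cantat--Zeghib. It covers dimension $n$ for $n\ge10$, and all dimensions up to $2n-2$ for $n\ge 15$.

\begin{mainthm}\label{thm:classification}
Let $\Gamma<\SL(n,\bZ)$ have finite index, and let $\rho:\Gamma\to\Bir(X)$ be a non-regularizable action with $\dim X\le\min(2n-2,n^2/8)$. There is a rational fibration of $X$, preserved fiberwise by a finite-index subgroup $\Gamma'$, whose geometric generic fiber is equivariantly birational to a quotient $A/F$. Here $A$ is an $n$-dimensional torus or is isogenous to the $n$-th power of an elliptic curve, $\Gamma'$ acts on $A$ by group automorphisms through the standard representation or its dual, and $F$ is a finite group of automorphisms of the variety $A$ commuting with $\Gamma'$.
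\end{mainthm}

The bound $2n-2$ is optimal, as the diagonal action on $\mathbb P^{n-1}\times(\bC^*)^n$ shows. If a prime is inverted, Kummer factors disappear:

\begin{mainthm}\label{thm:S-arithmetic}
Let $N\ge 2$ and let $\Gamma<\bG(\bQ)$ be commensurable with $\bG(\bZ[1/N])$. Every birational action of $\Gamma$ on a complex projective variety of dimension at most $n^2/8$ is regularizable.
\end{mainthm}

The proofs rest on the following criterion. Let $U$ be a smooth variety, let $x\in U$, and let $Y\subset U$ be a subvariety through $x$, smooth at $x$. An element of $\wh{\mathcal O}_{U,x}$ is \emph{algebraic} if it is algebraic over $\bC(U)$. We call it \emph{moderate along $Y$} if it can be written as
\begin{equation}\label{eq:moderate}
\sum_\beta p_\beta(u)\,s^\beta,\qquad \deg p_\beta=O(1+|\beta|),
\end{equation}
where $u$ and $s$ are finite tuples of algebraic elements, the entries of $s$ vanish on $Y$, and the $p_\beta$ are polynomials.

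\begin{mainthm}\label{thm:criterion}
Let $\Delta$ be a group of automorphisms of $U$ fixing $x$, such that $\Delta\cdot T_xY$ is Zariski dense in $T_xU$. Let $f_1,\dots,f_l\in\wh{\mathcal O}_{U,x}$ be moderate along $Y$. If the field $\bC(U)(f_1,\dots,f_l)$ is $\Delta$-stable, then the $f_i$ are algebraic.
\end{mainthm}

Here is how the criterion is used. The $p$-adic method of Bass--Lubotzky \cite{BL} and Cantat--Xie \cite{CX} extends the action to a $p$-adic Lie group acting on a polydisk. A dimension count gives points fixed by an arithmetic subgroup of $\SL_m$ with $m$ close to $n$ (\S\ref{sec:padic}). At such a point the action of this subgroup is formally linear. Theorem~\ref{thm:criterion} shows that, on certain fixed loci, the addition of the linear coordinates is algebraic (\S\ref{sec:fixed}). This produces two commutative algebraic groups. If both are vector groups, the action is regularizable (\S\ref{sec:vector}). Otherwise one of them has a toric or abelian quotient, from which we build the Kummer factor (\S\ref{sec:kummer}).

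Proving algebraicity by bounding orders of vanishing is a classical idea; see \cite{HM,Bost,BM}, where the bound comes from positivity of a normal bundle. In Theorem~\ref{thm:criterion} it comes from the translates of $Y$. The growth condition \eqref{eq:moderate} is that of Monsky--Washnitzer \cite{MW}, and formal linearization of lattice actions is taken from Cairns--Ghys \cite{CG}.

Our method says nothing about lattices of small $\bQ$-rank, in particular about uniform lattices. It also needs a bound of order $n^2$ on the dimension, since it relies on large stabilizers. Beyond dimension $2n-2$ we do not describe the action along the fibers of the Kummer factor.

\section{Algebraicity via multiplicity estimates}\label{sec:algebraicity}

\subsection{Moderate series}
Let $U,x,Y$ be as in \S\ref{ss:main}, and put $d=\dim U$. A hat denotes formal completion at $x$. We write $\ord_x$ and $\ord_Y$ for the orders of vanishing at $x$ and along $Y$. The algebraic elements of $\wh{\mathcal O}_{U,x}$ are those which are regular on an \'etale neighborhood of $x$. A formal map is algebraic if its coordinates are. Algebraicity is preserved by composition, differentiation and the implicit function theorem.

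In an algebra with a chosen finite set of generators, $\deg c$ denotes the least degree of a polynomial representing $c$, and $\deg 0=-\infty$. If $R$ is the coordinate ring of a connected affine \'etale neighborhood of $x$ in $U$ or in $Y$, B\'ezout's theorem gives a constant $C$ such that
\begin{equation}\label{eq:bezout}
\ord_x c\le C\deg c\qquad(0\ne c\in R).
\end{equation}

\begin{lem}\label{lem:expansion}
Let $(y,t)$ be algebraic coordinates at $x$ with $\wh Y=\{t=0\}$. A series $f=\sum_\alpha c_\alpha(y)t^\alpha$ is moderate along $Y$ if and only if the $c_\alpha$ lie in the coordinate ring $R$ of one affine \'etale neighborhood of $x$ in $Y$, and $\deg c_\alpha=O(1+|\alpha|)$. If $f$ is regular on an affine open set $U_0$ on which $(y,t)$ are \'etale coordinates, one may take $R=\mathcal O(Y\cap U_0)$.
\end{lem}

\begin{proof}
Suppose that $f$ is regular on an affine \'etale neighborhood on which $(y,t)$ are \'etale coordinates. Then $c_\alpha=\partial_t^\alpha f|_Y/\alpha!$, and each derivation raises degrees by a bounded amount. This proves the last assertion, and gives the expansion for every algebraic $f$. Now substitute the expansions of $u$ and $s$ in \eqref{eq:moderate}. Only the terms with $|\beta|\le|\alpha|$ contribute to $c_\alpha$, and their contributions have degree $O(1+|\alpha|)$. The converse is clear.
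\end{proof}

It follows from the lemma that substituting moderate series which vanish on $Y$ into an arbitrary formal power series gives a moderate series.

\subsection{Proof of Theorem~\ref{thm:criterion}}
\begin{proof}
Add to the $f_i$ generators of the coordinate ring of an affine neighborhood of $x$. Let $E_D$ be the space of polynomials of degree at most $D$ in the $f_i$. By Lemma~\ref{lem:expansion}, the coefficient of $t^\alpha$ in an element of $E_D$ has degree $O(D+|\alpha|)$. Apply \eqref{eq:bezout} to a non-zero coefficient with $|\alpha|$ minimal. We obtain an integer $C\geq1$ such that, for $D\ge1$,
\begin{equation}\label{eq:key}
\ord_x\varphi\le C(D+\ord_Y\varphi)\qquad(0\neq\varphi\in E_D).
\end{equation}

By density, there is a finite set $S\subset\Delta$ such that no non-zero form of degree less than $2dC$ vanishes on $\Sigma=\bigcup_{\gamma\in S}\gamma T_xY$. Let $I$ be the ideal of $\Sigma$. By Ein--Lazarsfeld--Smith \cite[Theorem~A]{ELS}, a polynomial vanishing to order $dj$ along each component of $\Sigma$ lies in $I^j$. Hence a non-zero form vanishing to order $\nu$ along $\Sigma$ has degree at least
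\begin{equation}\label{eq:waldschmidt}
2dC\lfloor \nu/d\rfloor\ge 2C\nu-2dC.
\end{equation}

Since the field is $\Delta$-stable, there are an integer $e$ and a non-zero $q\in E_e$ with $q\,\gamma^*f_i\in E_e$ for all $i$ and all $\gamma\in S$. Let $0\ne\varphi\in E_D$ and put $\mu=\ord_x\varphi$. For $\gamma\in S$ we have $q^D\gamma^*\varphi\in E_{eD}$, so \eqref{eq:key} gives
\[
\mu\le C'D+C\ord_{\gamma Y}\varphi,\qquad C'=C(e+\ord_Yq).
\]
The constant $C'$ depends on $S$, but the coefficient of $\ord_{\gamma Y}\varphi$ does not. Put $\nu=\min_{\gamma\in S}\ord_{\gamma Y}\varphi$. The initial form of $\varphi$ has degree $\mu$ and vanishes to order at least $\nu$ along $\Sigma$. By \eqref{eq:waldschmidt},
\[
\mu\ge 2C\nu-2dC\ge 2\mu-2C'D-2dC.
\]
Thus $\mu=O(D)$, and $\dim E_D=O(D^d)$. The field generated by the $f_i$ therefore has transcendence degree $d$.
\end{proof}

\subsection{Flows}
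We will need one more estimate of the same kind.

\begin{lem}\label{lem:flow}
Let $\gamma$ be an automorphism of $U$ fixing $x$. Suppose that in some formal coordinates $\gamma=1+\tau$, with $\tau$ linear and $\tau^2=0$. Let $\xi$ be the formal vector field generating the flow $\phi_s=1+s\tau$. If $\xi$ is algebraic, then so is the map $(s,z)\mapsto\phi_s(z)$.
\end{lem}

\begin{proof}
Let $z_1,\dots,z_d\in\mathcal O_{U,x}$ be local coordinates. Let $R$ be the ring of a connected affine \'etale neighborhood on which $\xi$ and the $z_i$ are regular. Let $E_D$ be the space of polynomials of degree at most $D$ in $s$, the $z_i$ and the $z_i\circ\phi_s$. We expand its elements in the linear coordinates, with coefficients in $\bC[s]$. The homogeneous part of degree $j$ has degree at most $D+j$ in $s$.

Take $0\ne\varphi\in E_D$. Let $\mu$ be its order in the space variables, and let $\nu_j$ be its order along $s=j$, for $j\in\bZ$. The homogeneous part of degree $\mu$ is divisible by every $(s-j)^{\nu_j}$, so
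\begin{equation}\label{eq:teeth}
\textstyle\sum_j\nu_j\le D+\mu.
\end{equation}
The series $\partial_s^{\nu_j}\varphi(j,\cdot)\circ\gamma^{-j}$ is non-zero, of order at least $\mu$. It is a sum of terms $P(z\circ\gamma^{-j})\,c$, where $\deg P\le D$, and where $c\in R$ is obtained by applying $\xi$ at most $\nu_j$ times to a polynomial of degree at most $D$ in $z$. Clear the denominators of $z\circ\gamma^{-j}$ and use \eqref{eq:bezout}. We get $\mu\le C_jD+C\nu_j$, with an integer $C\ge1$ independent of $j$. Summing over $1\le j\le 2C$ and using \eqref{eq:teeth} gives $\mu=O(D)$. Hence $\dim E_D=O(D^{d+1})$, and the $z_i\circ\phi_s$ are algebraic over $\bC(s,z)$.
\end{proof}

\section{Fixed points of special linear groups}\label{sec:fixed}

\subsection{Fixed points of type $(a,b)$}
Let $W$ be a $\bQ$-vector space; we use the same letter for its complexification. Let $\Lambda$ be an arithmetic subgroup of $\SL(W)$ acting by automorphisms on a smooth variety $U$. A fixed point $x$ has \emph{type $(a,b)$} if $\wh U$ is equivariantly isomorphic to the completion at the origin of
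\[
V=T\oplus W^a\oplus (W^*)^b,
\]
where $T$ is a trivial module. We fix such an isomorphism and write points of $V$ as $(z,v,w)$, with $v=(v_1,\dots,v_a)$ and $w=(w_1,\dots,w_b)$. These \emph{linear coordinates} are not algebraic in general: on $(\bC^*)^n$ they are logarithms.

All decompositions of $W$ in this section are rational. Given $W=L\oplus W_0$, we regard $\SL(W_0)$ as acting trivially on $L$, and $L^*$ as the annihilator of $W_0$. Then $x$ also has type $(a,b)$ for $\SL(W_0)$. Let $J<\SL(W)$ be a $\bQ$-subgroup in which $\Lambda\cap J$ is Zariski dense. The fixed scheme of $\Lambda\cap J$ has completion $\wh{V^J}$, so it is smooth at $x$. We denote by $U^J$ the smooth locus of its component through $x$.

We use the following facts from invariant theory.
\begin{enumerate}
\item[(I1)] If $W=L\oplus W_0$ and $\dim L\ge\max(a,b)$, the $\SL(W)$-translates of $T\oplus L^a\oplus(L^*)^b$ are Zariski dense in $V$.
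\item[(I2)] Suppose that $a<\dim W$ and $b+1<\dim W$. The invariant formal functions on $V$ are the series in $z$ and the pairings $w_j(v_i)$. The equivariant formal maps $V\to W$ are the sums $\sum\lambda_iv_i$ with $\lambda_i$ invariant.
\end{enumerate}
For (I1), reduce to $a=b=\dim L$; for generic $(v,w)$ the span of the $v_i$ is then complementary to the common kernel of the $w_j$. Statement (I2) is the first fundamental theorem for $\SL(W)$; see \cite{Weyl}.

\subsection{Extension from a fixed locus}

\begin{lem}\label{lem:reynolds}
Let $W=L_1\oplus W_0$ with $\dim W_0\ge2$. Put $Y_0=U^{\SL(W)}$ and $Y=U^{\SL(W_0)}$. Let $M$ be a finite-dimensional $\SL(W)$-module. Assume that an equivariant polynomial map $W^a\oplus(W^*)^b\to M$ is zero whenever it vanishes on $L_1^a\oplus(L_1^*)^b$. If $f:\wh U\to M$ is equivariant and $f|_Y$ is moderate along $Y_0$, then $f$ is moderate along $Y_0$.
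\end{lem}

\begin{proof}
Put $H=\SL(W)$. Let $I$ be the ideal of $Y_0$ near $x$, and let $\cN$ be its conormal space at $x$. The module $I/I^2$ embeds in $\wh{\mathcal O}_{Y_0,x}\otimes\cN$, so it is a union of finite-dimensional $H$-modules. Choose an equivariant section of $I/I^2\to\cN$. The non-trivial $\SL(W_0)$-isotypic part of its image maps to zero in the conormal module of $Y_0$ in $Y$, so it lifts to the ideal of $Y$. We thus obtain \'etale coordinates $(y,t)$ on an affine neighborhood $U_0$ of $x$ with three properties: $Y_0=\{t=0\}$; the variety $Y$ is defined by some of the $t_j$; and $\Lambda$ acts on the $t_j$ by constant matrices modulo $I^2$.

Let $R\supset\mathcal O(Y_0\cap U_0)$ be a ring given by Lemma~\ref{lem:expansion} for $f|_Y$, with generators $u_i=u_i(y)$. For a large integer $\kappa$ and for $l\in\bZ$, put
\[
\cM_l=\Big\{\sum c_\alpha t^\alpha:\ c_\alpha\in R,\ \deg c_\alpha\le l+\kappa|\alpha|\Big\}.
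\]
These spaces are $t$-adically closed, and $\cM_l\cM_{l'}\subset\cM_{l+l'}$. We claim that they are $\Lambda$-stable.

Let $\gamma$ lie in a finite symmetric generating set of $\Lambda$. The functions $\gamma^*y_j$ and $\gamma^*t_j$ are regular on the affine open set $U_0\cap\gamma^{-1}U_0$, which contains $Y_0\cap U_0$. By Lemma~\ref{lem:expansion}, their coefficients lie in $R$ and have degree $O(1+|\alpha|)$. The same is then true of
\[
\gamma^*u_i=\sum_\beta\frac{\partial_y^\beta u_i}{\beta!}\,(\gamma^*y-y)^\beta.
\]
The constant term of $\gamma^*u_i$ is $u_i$, and the linear term of $\gamma^*t_j$ has constant coefficients. So for large $\kappa$ we have $\gamma^*u_i\in\cM_1$ and $\gamma^*t_j\in\cM_{-\kappa}$, which proves the claim. The image of $\cM_l$ modulo any power of $(t)$ is finite-dimensional and $\Lambda$-stable, hence an $H$-module.

Increase $\kappa$ and choose $l$ so that the coefficients of $f|_Y$ satisfy the bound defining $\cM_l$. We construct by induction elements $g_j\in(\cM_l\otimes M)^H$ with $f\equiv g_j$ modulo $(t)^j$, starting with $g_0=0$. The part $\sigma$ of degree $j$ in $t$ of $f-g_j$ belongs to
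\[
\bC[[y]]\otimes(\operatorname{Sym}^j\cN\otimes M)^H.
\]
The coefficients of $\sigma|_Y$ lie in $R$ and have degree at most $l+\kappa j$. By hypothesis, restriction to $Y$ is an injective $\bC$-linear map on the second tensor factor. Hence the coefficients of $\sigma$ satisfy the same conditions. By complete reducibility, $\sigma$ is the leading term of an element of $(\cM_l\otimes M)^H$, which we add to $g_j$ to obtain $g_{j+1}$. In the limit, $f\in\cM_l\otimes M$.
\end{proof}

\begin{prop}\label{prop:extension}
Let $W=L\oplus W_0$ with $\dim L\ge 2\max(a,b)$ and $\dim W_0\ge2$. Put $Y=U^{\SL(W_0)}$.
\begin{enumerate}
\item Let $f$ be an equivariant formal map from $\wh U$ to a finite-dimensional $\SL(W)$-module. If $f|_Y$ is algebraic, then $f$ is algebraic.
\item Let $B$ be a commutative algebraic group and let $f:\wh U\to\Lie(B)\otimes W$ be equivariant. Let $f_j$ be its components in a rational basis adapted to $L\oplus W_0$. If all the maps $\exp_Bf_j$ are algebraic on $Y$, then they are algebraic.
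\end{enumerate}
\end{prop}

\begin{proof}
Split the basis of $L$ to write $L=L_0\oplus L_1$ with both dimensions at least $\max(a,b)$. Put $W_2=L_1\oplus W_0$ and $Y_0=U^{\SL(W_2)}$. By (I1), Lemma~\ref{lem:reynolds} applies to $\SL(W_2)$ and to any module. By (I1) again, $\Lambda\cdot T_xY_0$ is Zariski dense in $T_xU$.

In case (1), the components of $f$ are therefore moderate along $Y_0$. They generate a $\Lambda$-stable field over $\bC(U)$, and Theorem~\ref{thm:criterion} applies.

In case (2), we may assume that $\Lambda$ consists of integer matrices. Then $(\exp f_j)_j$ is an equivariant map to $B^{\dim W}$, so the pull-backs of the regular functions on an affine neighborhood of the origin generate a $\Lambda$-stable field. It remains to see that they are moderate along $Y_0$. If $j$ indexes a vector of $L_0$, then $\exp f_j$ is $\SL(W_2)$-invariant, and Lemma~\ref{lem:reynolds} applies to its coordinates. The other $f_j$ form an equivariant map to $\Lie(B)\otimes W_2$, which vanishes on $Y_0$. On $Y$ they are logarithms of algebraic maps sending $Y_0$ to the origin, so they are moderate there. By Lemma~\ref{lem:reynolds} they are moderate on $U$. Since they vanish on $Y_0$, their exponentials are moderate too.
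\end{proof}

\subsection{The transversal groups}\label{ss:transversal}
Let $W_0$ be a direct summand of $W$, with a decomposition
\begin{equation}\label{eq:W0}
W_0=L'\oplus L''\oplus P,\qquad \dim L'=\dim L''>\max(a,b,1),\quad \dim P\ge2.
\end{equation}
Let $J$ be the pointwise stabilizer of $L'$ in $\SL(W_0)$. It fixes no non-zero vector of $W_0^*$. Put $Y=U^{\SL(W_0)}$ and $Z=U^J$. In linear coordinates, $\wh Z$ is the completion of $\wh Y\times (L')^a$. This makes $\wh Z$ a commutative formal group over $\wh Y$.

This is the only $\SL(L')$-invariant structure of commutative formal group on $\wh Z$ over $\wh Y$. Indeed, by (I2) an invariant retraction onto $\wh Y$ is the projection, and the logarithm of an invariant group law is the identity in the linear coordinates.

\begin{prop}\label{prop:addition}
The projection $\wh Z\to\wh Y$ and the addition $\wh Z\times_{\wh Y}\wh Z\to\wh Z$ are algebraic.
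\end{prop}

\begin{proof}
Let $J_1$ be the pointwise stabilizer of $L'\oplus L''$ in $\SL(W_0)$, and put $Z_1=U^{J_1}$. The group $\Lambda\cap\SL(L'\oplus L'')$ acts on $Z_1$, and $x$ is a fixed point of type $(a,0)$. Write the linear coordinates on $Z_1$ as $(y,v',v'')$, with $v'\in(L')^a$ and $v''\in(L'')^a$. Consider
\[
\pi:\wh Z_1\to\wh Z,\qquad \pi(y,v',v'')=(y,v').
\]
Let $h$ be a function on $Z$ regular at $x$. Then $h\circ\pi$ is $\SL(L'')$-invariant and restricts to $h$ on $Z$, which is the fixed locus of $\SL(L'')$ in $Z_1$. There are no non-constant invariants on $(L'')^a$. So Lemma~\ref{lem:reynolds}, applied to $\SL(L'')$ with $L_1=0$ and $M=\bC$, shows that $h\circ\pi$ is moderate along $Z$. This function is also invariant under the unipotent group $\Lambda\cap(1+\Hom(L',L''))$. The translates of $T_xZ$ under this group are dense in $T_xZ_1$, because $a\le\dim L'$. By Theorem~\ref{thm:criterion}, $\pi$ is algebraic.

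Choose an isomorphism $\tau:L''\to L'$ with $\gamma=1+\tau\in\Lambda$. The maps
\[
\pi_j=\pi\circ\gamma^j:(y,v',v'')\mapsto(y,v'+j\tau v'')
\]
are algebraic. The restriction of $\pi_0$ to $\pi_1^{-1}(\wh Y)$ is an isomorphism onto $\wh Z$, and its inverse followed by $\pi_1$ is the projection to $\wh Y$. So the projection is algebraic. Next, $(\pi_0,\pi_1)$ is an algebraic isomorphism from $\wh Z_1$ to $\wh Z\times_{\wh Y}\wh Z$, which turns $\pi_2$ into $(v_0,v_1)\mapsto 2v_1-v_0$. Negation, doubling, halving and addition are all obtained from this operation.
\end{proof}

We now use two standard facts, over an algebraically closed field isomorphic to $\bC$.
\begin{enumerate}
\item[(F1)] A commutative formal group law given by algebraic power series is isomorphic, through algebraic power series, to the formal group of a connected commutative algebraic group.
\item[(F2)] An algebraic homomorphism between the formal groups of two connected commutative algebraic groups has a non-zero multiple which is a homomorphism of algebraic groups.
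\end{enumerate}
Statement (F1) is Weierstrass' description of algebraic addition theorems, proved in this local form by Baro--de Vicente--Otero \cite{BVO1,BVO2}; compare \cite{HP}. For (F2), which holds over any field of characteristic zero, take the Zariski closure of the graph.

By Proposition~\ref{prop:addition}, the formal group $\wh Z$ is defined over an \'etale neighborhood of $x$ in $Y$. Applying (F1) to its geometric generic fiber gives a connected commutative algebraic group $\cB^+$, unique up to isogeny. Exchanging the roles of $W$ and $W^*$ gives a subvariety $Z^-$ with completion $\wh Y\times(L'^*)^b$ and a group $\cB^-$. We call $\cB^+$ and $\cB^-$ the \emph{transversal groups}. By (F2), $\cB^+$ is a vector group if and only if the logarithm, from $\wh Z$ to its vertical tangent bundle along $\wh Y$, is algebraic.

\section{Fixed points via $p$-adic analysis}\label{sec:padic}

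From now on $\Gamma<\bG(\bQ)$ is commensurable with $\bG(\bZ[1/N])$ for some $N\ge1$, and $\fg$ is the Lie algebra of $\bG$. We replace $\Gamma$ by finite-index subgroups freely.

\subsection{Two reductions}\label{ss:reductions}
Consider the following condition on an action.
\begin{enumerate}
\item[(A)] There is a closed subset of $\bG\times X\times X$ of dimension $\dim\bG+\dim X$ which contains $\{\gamma\}\times\operatorname{graph}\rho(\gamma)$ for all $\gamma$ in a finite-index subgroup.
\end{enumerate}
Condition (A) implies that $\rho$ is regularizable. Indeed, over a dense open subset $O\subset\bG$, the graphs are components of fibers of this closed set, so their degrees are bounded. The subgroup is Zariski dense, so each of its elements is a product of two of its elements lying in $O$. Degrees are submultiplicative up to a constant \cite{DS}, so they are bounded on $\Gamma$.

We say that the action has \emph{no first integral} if no finite-index subgroup preserves a non-constant rational function. In that case an algebraic function invariant under a finite-index subgroup is constant, since its minimal polynomial is invariant. Sections~\ref{sec:vector} and~\ref{sec:kummer} prove the following.

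\begin{prop}\label{prop:main}
Assume that $d=\dim X\le n^2/8$ and that there is no first integral. Then either \textup{(A)} holds, or $N=1$ and there is a Kummer factor in which $A$ is a single torus or abelian variety.
\end{prop}

\begin{proof}[Proof of Theorems~\ref{thm:dichotomy} and~\ref{thm:S-arithmetic}, assuming Proposition~\ref{prop:main}]
Pass to a finite-index subgroup whose field of invariants $K_0\subset\bC(X)$ has maximal transcendence degree. After passing to a further subgroup, $K_0$ is algebraically closed in $\bC(X)$. The geometric generic fiber $X_1$ of the corresponding fibration is an irreducible variety over $\overline{K_0}\cong\bC$, and the action on it has no first integral. Apply Proposition~\ref{prop:main} to $X_1$. Condition (A) for $X_1$ gives (A) for $X$ by taking a Zariski closure. A Kummer factor of $X_1$ is defined over a finite extension of $K_0$, because $\Gamma$ is finitely generated, so it spreads out to a Kummer factor of $X$.

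Finally, suppose that there is a Kummer factor. By superrigidity, some element has an eigenvalue of modulus greater than $1$ on the first homology of a fiber of $A$. Its first dynamical degree is greater than $1$ on $A$, hence on $X'$ and on $X$ by \cite{DN}. So $\rho$ is not regularizable.
\end{proof}

\subsection{The analytic action}\label{ss:analytic}
The group $\Gamma$ has property (T), so by \cite{Cornulier,LU} it acts by automorphisms on a smooth variety $U$ birational to $X$. Its congruence kernel is finite by Raghunathan \cite{Raghunathan}. The method of Cantat--Xie \cite[\S\S2--4]{CX} therefore gives the following, after passing to a finite-index subgroup.

\emph{There are a prime $p\nmid N$ and an identification $\bC\cong\overline{\bQ}_p$ under which $U$ and the action are defined over $\bQ_p$. There is a $\Gamma$-invariant open polydisk $\cU\subset U(\bQ_p)$. The closure $G_0$ of $\Gamma$ in $\bG(\bQ_p)$ is compact and open, and the action on $\cU$ extends to an analytic action of $G_0$.}

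We recall the reason. One embeds a finitely generated ring of definition in $\bZ_p$. A finite-index subgroup then acts on a residue disk by Tate-analytic maps congruent to the identity modulo $p$. This action extends to the pro-$p$ completion, which is virtually an open subgroup of $\bG(\bQ_p)$ by the congruence subgroup property.

Thus $\fg$ acts on $\cU$ by analytic vector fields. Algebraic power series over $\overline{\bQ}_p$ converge near their center, and an algebraic germ killed by $\fg$ is invariant under a finite-index subgroup of $\Gamma$.

The relative root system of $\bG$ is classical. Number its simple roots $\alpha_1,\dots,\alpha_r$ in the usual way, so that $\alpha_1,\dots,\alpha_{n-1}$ form a diagram of type $A_{n-1}$. By Borel--Tits \cite[Th\'eor\`eme~7.2]{BT}, there is a $\bQ$-homomorphism $\SL_n\to\bG$ with finite kernel which sends the diagonal torus into the given maximal split torus and the simple root groups into those of $\alpha_1,\dots,\alpha_{n-1}$. We let subgroups of $\SL_n$ act through it. After a conjugation, this description is valid in any basis of $\bQ^n$ of determinant $1$.

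\subsection{Large stabilizers}\label{ss:stabilizers}
Put $k=\lfloor 3n/20\rfloor\ge1$ and $m=n-k$. Since $n\ge 10$ and $d\le n^2/8$, we have
\begin{equation}\label{eq:numerics}
d<\frac{3n}{20}\cdot\frac{17n}{20}<(k+1)m,\qquad d+2<\frac{m(m-1)}2,
\end{equation}
and
\begin{equation}\label{eq:room}
m\ge(2k+4)+k+\max(k,2).
\end{equation}
For \eqref{eq:room}, note that $n\ge10$ if $k=1$, that $n\ge 14$ if $k=2$, and that $n\ge 20k/3\ge5k+5$ if $k\ge3$.

\begin{lem}\label{lem:stabilizer}
Let $\bQ^n=W_0\oplus W_0^c$, where $W_0=0$ or $k<\dim W_0\le m$. Let $y\in\cU$ be a zero of $\fsl(W_0)$. Arbitrarily close to $y$ there is a point $x$ with the following property. For some decomposition $\bQ^n=W\oplus W^c$ with $\dim W=m$, $W\supset W_0$ and $W^c\subset W_0^c$, the point $x$ is fixed by an arithmetic subgroup of $\SL(W)$, and it has type $(a,b)$ with $a+b\le k$.
\end{lem}

\begin{proof}
The isotropy algebra $\fh\subset\fsl_n(\bQ_p)$ of $y$ has codimension at most $d$. Let $n_1\ge n_2\ge\cdots$ be the dimensions of the composition factors of the $\fh$-module $\bQ_p^n$. Then $\fh$ lies in a parabolic subalgebra of codimension $\sum_{i<j}n_in_j$. This sum is at least $n(n-n_1)/2$, so $n-n_1\le n/4$. It is also at least $n_1(n-n_1)$, so $n-n_1\le k$ by \eqref{eq:numerics}.

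The image of $\fh$ in $\mathfrak{gl}_{n_1}(\bQ_p)$ is irreducible, of codimension at most $d+1$. An irreducible subalgebra which does not contain $\fsl_{n_1}$ has dimension at most $n_1(n_1+1)/2+1$. This is classical in the absolutely irreducible case \cite{Dynkin}, and otherwise the dimension is at most $n_1^2/2$. By \eqref{eq:numerics}, the image contains $\fsl_{n_1}$.

Choose a Levi subalgebra of $\fh$ containing $\fsl(W_0)$. It has an ideal isomorphic to $\fsl_{n_1}$ which acts irreducibly on a summand $W'$ of dimension $n_1$. An invariant complement $W''$ has dimension at most $k$, so this ideal and $\fsl(W_0)$ both act trivially on $W''$. Hence the ideal is $\fsl(W')$, and over $\bQ_p$ we have
\[
W_0\subset W',\qquad W_0^c=(W'\cap W_0^c)\oplus W''.
\]
Rational decompositions are dense among $p$-adic ones. So there is an element $g\in\SL(W_0^c)(\bQ_p)$, as close to $1$ as we like, which makes this decomposition rational. Put $x=gy$, and let $W\supset W_0$ be a rational summand of $gW'$ of dimension $m$. An open subgroup of $\SL(W)(\bQ_p)$ fixes $x$, hence so does an arithmetic subgroup $\Lambda$.

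Finite-dimensional complex representations of $\Lambda$ are semisimple and virtually algebraic \cite{Margulis}. Semisimplicity, applied to the spaces of jets at $x$, linearizes the action formally. Since $d<m(m-1)/2$, the only possible non-trivial summands of $T_xU$ are $W$ and $W^*$. There are at most $k$ of them, by \eqref{eq:numerics}.
\end{proof}

At such a point, the analytic action of $\fsl(W)$ agrees with the formal linear one, as one sees on unipotent one-parameter subgroups.

Apply the lemma with $W_0=0$ to obtain a point $x_1$ and a space $W$. Choose a decomposition $W=L\oplus W_0$ with $\dim W_0=2k+4$, put $W_0^c=L\oplus W^c$, and decompose $W_0$ as in \eqref{eq:W0} with $\dim L'=k+1$. By \eqref{eq:room}, $\dim L\ge k+\max(k,2)$. We obtain subvarieties $Y\subset Z$ through $x_1$ and transversal groups $\cB^\pm$ as in \S\ref{ss:transversal}.

\section{Vector groups and regularization}\label{sec:vector}

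In this section we assume that $\cB^+$ and $\cB^-$ are vector groups, and we prove condition (A). Completions are taken at $x_1$.

\subsection{The moment map}
For $\eta\in\fsl(W)$, let $\xi_\eta$ denote the corresponding formal vector field.

\begin{lem}\label{lem:fields}
The vector fields $\xi_\eta$ on $\wh U$ are algebraic.
\end{lem}

\begin{proof}
Consider the cotangent bundle $U^\sharp=T^*U$, with its symplectic form $\omega$. The point $(x_1,0)$ has type $(a+b,a+b)$. Since $a+b\le k$, Propositions~\ref{prop:extension} and~\ref{prop:addition} apply to it, with the same decompositions. Let $Y^\sharp\subset Z^\sharp$ be the corresponding fixed loci.

The transversal groups of $U^\sharp$ are vector groups. Indeed, the projection $Z^\sharp\to Z$ is fiberwise linear and surjective in the linear coordinates. By (F2), a multiple of it defines a surjection from the transversal group of $U^\sharp$ to $\cB^+$. The formal kernel is an affine subspace of a cotangent fiber, with its usual addition, so its logarithm is algebraic. The transversal group is thus, up to isogeny, an extension of a vector group by a vector group. The same argument applies on the dual side.

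We keep the notation $\xi_\eta$ for the lifted vector fields on $U^\sharp$. Let $\tau\in\Hom(L,L')$ be such that $\gamma=1+\tau\in\Lambda$. In linear coordinates, $\gamma$ sends a point $y=(z,v,w)$ of $\wh Y^\sharp$ to the point $(y,\tau v)$ of $\wh Z^\sharp$. Hence
\[
\xi_\tau(y)=\log(\gamma y),
\]
and $\xi_\tau|_{Y^\sharp}$ is algebraic. By linearity this holds for all $\tau\in\Hom(L,L')$. Dually, $\xi_\sigma|_{Y^\sharp}$ is algebraic for all $\sigma\in\Hom(L',L)$.

Let $\mu:\wh U^\sharp\to\fsl(W)^*$ be the moment map: $\mu_\eta$ is the function which evaluates a covector on $\xi_\eta$. It is equivariant and satisfies
\[
\mu_{[\tau,\sigma]}=\pm\,\omega(\xi_\tau,\xi_\sigma).
\]
So $\mu_{[\tau,\sigma]}$ is algebraic on $Y^\sharp$. On $Y^\sharp$ the map $\mu$ takes $\SL(W_0)$-invariant values, so $\mu_\eta$ vanishes there for $\eta$ in $\fsl(W_0)$, $\Hom(L,W_0)$ or $\Hom(W_0,L)$. These spaces and the brackets $[\tau,\sigma]$ span $\fsl(W)$. Thus $\mu|_{Y^\sharp}$ is algebraic, and $\mu$ is algebraic by Proposition~\ref{prop:extension}(1). This is the assertion.
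\end{proof}

\subsection{Proof of condition \textup{(A)}}
\begin{proof}
Take a non-zero $\tau\in\fsl(W)$ with $\tau^2=0$ and $1+\tau\in\Lambda$. By Lemmas~\ref{lem:fields} and~\ref{lem:flow}, the analytic map $(s,z)\mapsto\exp(s\tau)z$ is algebraic on a neighborhood of $(0,x_1)$. The same holds for $\Ad(\gamma)\tau$ whenever $\gamma\in\Gamma$ lies in a small enough open subgroup of $G_0$. Such elements $\gamma$ are Zariski dense in $\bG$, and $\fg$ is simple over $\bQ$. So we can choose a basis $\tau_1,\dots,\tau_l$ of $\fg$ among these conjugates. The map
\[
(s_1,\dots,s_l)\mapsto\exp(s_1\tau_1)\cdots\exp(s_l\tau_l)
\]
is a morphism to $\bG$, \'etale at the origin. It follows that the action map $G_0\times\cU\to\cU$ is algebraic near $(1,x_1)$. The Zariski closure of its local graph satisfies (A).
\end{proof}

\section{Tori, abelian varieties and Kummer factors}\label{sec:kummer}

We now assume that one of the transversal groups is not a vector group, and that there is no first integral. Composing with the inverse transpose of $\SL_n$ if necessary, we may suppose that this group is $\cB^+$. Let $B$ be its maximal abelian quotient if that is non-zero, and its maximal toric quotient otherwise. By Chevalley's theorem, $B\ne0$.

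\subsection{A general fixed point}
Over a smaller \'etale open set of $Y$, the group $\cB^+$ spreads out to a smooth group scheme, the isomorphism of (F1) extends, and $B$ spreads out to a quotient which is a split torus or a polarized abelian scheme. This open set may miss $x_1$, so we move the base point.

Near $x_1$, the varieties $Y$ and $Z$ are the analytic zero schemes of $\fsl(W_0)$ and $\Lie J$, and the $\bQ_p$-points of $Y$ are Zariski dense in $Y$. Apply Lemma~\ref{lem:stabilizer}, with the given $W_0$, to a general such point. We obtain a point $x\in Y$ which lifts to the \'etale open set above, and a new space $W=L\oplus W_0$ for which $x$ has type $(a,b)$. The varieties $Y$ and $Z$ are unchanged. So is the group law, by the uniqueness in \S\ref{ss:transversal}. From now on completions and linear coordinates are taken at $x$.

Write $L=L_1\oplus L_0$ with $\dim L_1=k$, and put $W_2=W_0\oplus L_1$. Choose a basis $e_1,\dots,e_n$ of $\bQ^n$ of determinant $1$ by listing bases of $L',L'',P,L_1,L_0,W^c$ in this order. Let $\fg_1$, respectively $\fg_2$, be the subalgebra of $\fg$ generated by the root spaces of the $\pm\alpha_i$ with $i>\dim W_0$, respectively $i>\dim W_2$. Then:
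\begin{enumerate}
\item[(G1)] $\fg_1$ is $\bQ$-simple, contains $\fsl(L)$ and $\fg_2$, and commutes with $\fsl(W_0)$;
\item[(G2)] $\fg_2$ commutes with $\fsl(W_2)$, and together with $\fsl(W)$ it generates $\fg$.
\end{enumerate}
Only the generation statement needs comment. Since $\dim L_0\ge2$, the root spaces of $\pm\alpha_{m-1}$ lie in $\fg_2$. The Weyl group of $\SL(W)$ carries them to those of $\pm\alpha_i$ for every $i<m$.

\begin{lem}\label{lem:constant}
Near $x$ the group scheme $B$ is constant, with fiber $B_0$. The resulting algebraic map $\chi:\wh Z\to\wh B_0$ is killed by $\fg_1$.
\end{lem}

\begin{proof}
We work over the henselization of $Y$ at $x$. An element $\gamma\in\Lambda\cap\SL(L)$ preserves the group law of $\wh Z$, and is the identity on the fiber over $x$. By (F2), a multiple $e\gamma$ defines a homomorphism $B\to\gamma^*B$ at the generic point. It extends over the base, as homomorphisms of tori or of abelian schemes over a normal base do \cite[Ch.~I]{FC}. On the closed fiber it is multiplication by $e$, as one sees on Lie algebras. It therefore kills the finite \'etale group $B[e]$ and is divisible by $e$. So $\gamma$ induces a homomorphism
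\[
\beta:B\to\gamma^*B
\]
which is the identity on the closed fiber. By rigidity, $\beta$ is an isomorphism and, in the abelian case, it respects polarizations and level structures. Hence the moduli map $j$ of $B$ is invariant under $\gamma$. If $B$ is constant then $\beta$ is the identity, so $\chi$ is invariant under $\gamma$. In other words, $\fsl(L)$ kills $j$, and it kills $\chi$ if $B$ is constant.

Let $\bG_1$ be the subgroup of $\bG$ with Lie algebra $\fg_1$, and let $g\in\Gamma\cap\bG_1$ be $p$-adically close to $1$. The same argument applies at $gx$ to the conjugate of $\SL(W)$ by $g$, with the same $Y$ and $Z$. By the identity theorem on a small polydisk, the conclusions hold with $\Ad(g)\fsl(L)$ in place of $\fsl(L)$. These subalgebras span $\fg_1$, by (G1) and Borel's density theorem.

It remains to prove that $j$ is constant in the abelian case. Let $h$ be one of its local coordinates. It is an algebraic $\SL(L)$-invariant function on $\wh Y$. By (I2) it extends to an $\SL(W)$-invariant function $\tilde h$ on $\wh U$, which is algebraic by Proposition~\ref{prop:extension}(1). Let $\eta\in\fg_2$. The function $\eta\tilde h$ is $\SL(W_2)$-invariant. It vanishes on $Y$, because $\eta$ is tangent to $Y$ and kills $h$. By (I1) it is zero. So $\fg$ kills $\tilde h$ by (G2), and $\tilde h$ is constant since there is no first integral.
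\end{proof}

\subsection{Logarithmic coordinates}
In linear coordinates, $\log\chi$ is a non-zero linear map $(L')^a\to\Lie B_0$ depending on $y\in\wh Y$. After reordering the basis of $L'$, it is non-zero on $(\bC e_1)^a$. Write
\[
\log\chi(y,c_1e_1,\dots,c_ae_1)=\sum_{i=1}^a c_i\lambda_i(y),\qquad\lambda_i:\wh Y\to\Lie B_0.
\]
The $\lambda_i$ are $\SL(L)$-invariant by Lemma~\ref{lem:constant}. By (I2) they extend to $\SL(W)$-invariant maps $\tilde\lambda_i$ on $\wh U$. Define
\[
f=\sum_{i=1}^a\tilde\lambda_i\otimes v_i=\sum_{j=1}^mf_j\otimes e_j:\ \wh U\to\Lie(B_0)\otimes W.
\]
This map is non-zero and $\SL(W)$-equivariant.

\begin{lem}\label{lem:finite}
The maps $\exp f_j$ are algebraic, and $f_1$ generates a finite-dimensional $\fg$-module.
\end{lem}

\begin{proof}
If $e_j\in W_0$, then $f_j$ vanishes on $Y$. If $e_j\in L$, choose an integer $c\neq0$ such that $\gamma=1+c\,e_1\otimes e_j^*$ lies in $\Lambda$. It maps $\wh Y$ into $\wh Z$, and
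\[
\exp(cf_j(y))=\chi(\gamma y)\qquad(y\in\wh Y).
\]
So $\exp f_j$ is algebraic on $Y$ for every $j$. The first assertion follows from Proposition~\ref{prop:extension}(2).

We next show that each $\eta\in\fg_2$ kills $f_1$. Use primes for projections to $W_2$. By (G2), $\eta f'$ is $\SL(W_2)$-equivariant. By (I2), it equals $\sum\theta_i\otimes v_i'$ for some $\SL(W_2)$-invariant maps $\theta_i$. The formal subvariety $\wh Y\times(\bC e_1)^a$ is the zero scheme of the stabilizer of $e_1$ in $\fsl(W_0)$, so $\eta$ is tangent to it. On this subvariety $f_1=\log\chi$, which $\eta$ kills by Lemma~\ref{lem:constant}. Hence the $\theta_i$ vanish on $Y$, and they are zero by (I1).

Let $M$ be the module generated by $f_1$ under the enveloping algebra of $\fg\otimes\bC$. Both $\fsl(W)$ and $\fg_2$ preserve a finite-dimensional space containing $f_1$, so they act locally finitely on $M$. By the theorem of Fernando and Kac \cite{Fernando}, the elements of a finite-dimensional complex Lie algebra which act locally finitely on a finitely generated module form a Lie subalgebra. By (G2) this subalgebra is all of $\fg\otimes\bC$. The Poincar\'e--Birkhoff--Witt theorem then shows that $M$ is finite-dimensional.
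\end{proof}

\subsection{Proof of Proposition~\ref{prop:main}}
We first record a standard fact about linear actions.

\begin{lem}\label{lem:cosets}
Let a finite-index subgroup of $\Gamma$ act by group automorphisms on a torus or abelian variety $A$. Assume that no finite-index subgroup fixes a non-zero vector of $\Lie A$. Then every invariant irreducible closed subvariety $S\subset A$ is a torsion translate of an invariant connected subgroup.
\end{lem}

\begin{proof}
Let $A^0$ be the connected stabilizer of $S$. The variety $S/A^0$ is of logarithmic general type \cite{Ueno,Iitaka}, so its automorphism group is finite \cite[Ch.~11]{IitakaBook}. A finite-index subgroup therefore fixes it pointwise. By semisimplicity \cite{Margulis}, this subgroup has no non-zero fixed vector in $\Lie(A/A^0)$, so its fixed points in $A/A^0$ form a finite group.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
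By \S\ref{sec:vector}, we may assume that we are in the situation of the present section. Put $K=\bC(U)$ and $Q=\exp f_1$. By Lemma~\ref{lem:finite}, $Q$ is a non-constant point of $B_0$ over a finite extension $K(Q)$ of $K$.

Suppose that $N\ge2$. Some diagonal element $\gamma$ of $\SL(W)$, $p$-adically close to $1$, maps into $\Gamma$ and satisfies $\gamma^*f_1=N^ef_1$ with $e>0$. Then $\gamma^*K(Q)=K(N^eQ)$ is contained in $K(Q)$ and has the same degree over $K$, so the two fields are equal. Applying negative powers of $\gamma$, we see that $Q$ is infinitely $N$-divisible in $B_0(K(Q))$. But $B_0(K(Q))/B_0(\bC)$ is a free abelian group. For a torus this is seen by taking divisors, and for an abelian variety it follows from the Lang--N\'eron theorem. This contradiction shows that $N=1$.

The module $M$ of Lemma~\ref{lem:finite} integrates to an algebraic representation of $\bG$. Choose a polydisk $\cU'$ around $x$ on which all elements of $M$ converge, and on which $f_1$ takes values in a small subgroup of $\Lie B_0$ where $\exp$ converges. A small open subgroup of $G_0$ preserves $\cU'$ and acts on $M$ through this representation. Let $\Gamma'$ be its intersection with $\Gamma$, and put
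\[
\cP=\sum_{\gamma\in\Gamma'}\bZ\,\gamma^*f_1\subset M.
\]
The representation $M$ is a summand of one defined over $\bQ$, in which $\Gamma'$ preserves a lattice. Hence $\cP$ is a free abelian group of finite rank. The group $\Gamma'$ acts by group automorphisms on $A_1=\Hom(\cP,B_0)$, and the map
\[
\Phi:\cU'\to A_1,\qquad \Phi(z)(h)=\exp h(z),
\]
is equivariant, algebraic and non-constant. Its coordinates generate a finite $\Gamma'$-stable extension of $K$ inside the field of meromorphic functions on $\cU'$. This extension defines $X'$, with an equivariant rational map $X'\dashrightarrow A_1$.

Every finite-index normal subgroup of $\Gamma'$ contains an elementary matrix $\gamma$ with $\gamma^*f_2-f_2=cf_1$ and $c\ne0$. Likewise $f_2\in\cP\otimes\bQ$. So the coinvariants of $\cP\otimes\bQ$ under this subgroup vanish, and it fixes no non-zero vector of $\Lie A_1$. By Lemma~\ref{lem:cosets}, the closure of the image of $\Phi$ is a torsion translate of a non-zero invariant connected subgroup $A$. A suitable multiple of $\Phi$ is a dominant equivariant map $X'\dashrightarrow A$. This is the Kummer factor.
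\end{proof}

\section{Actions in dimension at most $2n-2$}\label{sec:small}

\begin{proof}[Proof of Theorem~\ref{thm:classification}]
As in \S\ref{ss:reductions}, we replace $X$ by a geometric generic fiber and assume that there is no first integral. Condition (A) fails, so Proposition~\ref{prop:main} gives maps $X\dashleftarrow X'\dashrightarrow A$. The representation $\Lie A$ has no trivial summand and has dimension at most $2n-2$. It is therefore virtually the standard representation or its dual, say the former. In particular $\dim A=n$.

We claim that $\dim X'=n$. Choose a smooth model $U$ of $X'$ on which the action is regular. Restricting to an invariant open set, we may assume that $U\to A$ is a smooth morphism. Its image contains a torsion point. A finite-index subgroup preserves each component of the fiber over this point. The components have dimension at most $n-2$, so by \cite{CX} a smaller finite-index subgroup fixes the fiber pointwise. A point $x$ of the fiber then has type $(1,0)$ for $W=\bQ^n$, and the summand $T$ is the tangent space of the fiber.

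Apply Proposition~\ref{prop:addition} with $W_0=W$ and $\dim L'=2$. It shows that the invariant formal retraction of $\wh U$ onto the fiber is algebraic on $Z$. Since $b=0$, the variety $Z$ is the fixed locus of $\SL(L''\oplus P)$ near $x$. By Proposition~\ref{prop:extension}(1) with $L=L'$, the retraction is algebraic on $\wh U$. As there is no first integral, $T=0$. This proves the claim.

Let $X''$ be the Galois closure of $X'\dashrightarrow X$, with group $F$. The lifts to $X''$ of the transformations $\rho(\gamma)$, $\gamma\in\Gamma'$, form an extension of $\rho(\Gamma')$ by $F$. This is a group of birational transformations with property (T), so it is residually finite \cite{CX,Cornulier}. After shrinking $\Gamma'$, the action on $X'$ therefore lifts to an action on $X''$ which commutes with $F$.

The branch locus of the normalization of $A$ in $\bC(X'')$ is invariant. Since $\Lie A$ is irreducible, Lemma~\ref{lem:cosets} shows that it is finite. By purity it is empty. So $X''$ is birational to a connected finite \'etale cover $A''$ of $A$, which is again a torus or an abelian variety. A finite-index subgroup fixes a point above the origin, and so acts on $A''$ by group automorphisms. In the abelian case $\operatorname{End}(A'')\otimes\bQ$ contains the matrix algebra $M_n(\bQ)$, so $A''$ is isogenous to the $n$-th power of an elliptic curve. Finally, $X$ is equivariantly birational to $A''/F$.
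\end{proof}

\end{document}
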